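\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[a4paper,scale=0.77]{geometry}
\def\G{\mathcal G}
\def\K{\mathcal K}
\def\Lap{\mathcal L}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\i{\mathrm i}
\def\d{\mathrm d}
\def\SU{\mathrm{SU}}
\def\be{\mathbf e}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Divergence of eigenfunction expansions]
{Almost everywhere divergence of eigenfunction expansions on compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42C15; Secondary 22E30, 35P10, 43A50}
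\keywords{Eigenfunction expansions, Carleson's theorem, Rademacher--Menshov theorem, functional calculus, compact Lie groups}

\begin{abstract}
In this paper we prove that Carleson's theorem does not extend to eigenfunction expansions of Laplace--Beltrami operators. On every compact semisimple Lie group of rank at least five we exhibit left-invariant Riemannian metrics, arbitrarily close to a bi-invariant one, for which the expansion of a continuous function diverges almost everywhere. For these metrics the Rademacher--Menshov condition $\log(2+\Lap)f\in L^2$ for convergence is optimal. We also show that Carleson's theorem fails for smooth metrics on the two-sphere arbitrarily close to the round one.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Carleson}, Carleson proved that the Fourier series of a square integrable function on the circle converges almost everywhere, which settled a problem of Luzin. The same problem can be posed for the Laplace--Beltrami operator $\Lap\ge0$ of any closed Riemannian manifold. If $S_\lambda=\mathbf 1_{[0,\lambda]}(\Lap)$ denotes the partial sum of the eigenfunction expansion, one asks whether
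\begin{equation}\label{eq:Luzin}
 \lim_{\lambda\to\infty}S_\lambda f(x)=f(x)\quad\text{for almost every }x
\end{equation}
holds for all $f\in L^2$, or at least for all continuous $f$.

The question has a long history, for which we refer to Alimov, Il'in and Nikishin \cite{AIN}. In $L^p$ with $p<2$ negative results are classical, see \cite{AIN} and Kenig, Stanton and Tomas \cite{KST}. Fefferman \cite{Fefferman} found a continuous function on $\T^2$ with divergent rectangular sums, but these sums depend on two parameters and are not spectral. On compact Lie groups, Riesz means were studied by Clerc \cite{Clerc}, and polyhedral sums of central functions by Stanton and Tomas \cite{ST}. The general positive result rests on the Rademacher--Menshov theorem. It states that \eqref{eq:Luzin} holds whenever
\begin{equation}\label{eq:logcond}
 \log(2+\Lap)f\in L^2,
\end{equation}
see Meaney \cite{Meaney} for closed manifolds, Carbery and Soria \cite{CS} for $\R^n$, and Meaney, M\"uller and Prestini \cite{MMP} for Lie groups. Its proof uses nothing but orthogonality. We are not aware of a closed manifold of dimension at least two for which it was known whether the logarithm is needed.

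On a compact Lie group $\G$, Ruzhansky and Wirth \cite{RW} built functions of elliptic operators from functions of their matrix symbols, in the quantization of \cite{RT,RTW}. That calculus treats holomorphic functions, and so does not reach the projections $S_\lambda$. In this paper we use matrix symbols to analyse these projections, and we show that the answer to the question is negative. The operators are explicit. They have the form
\begin{equation}\label{eq:L}
 \Lap=\Lap_0-\epsilon\,(X_3Y_1+T_1X_1+T_2Y_2),
\end{equation}
where $\Lap_0$ is a bi-invariant Laplacian and $\epsilon\neq0$ is any sufficiently small real number. The left-invariant vector fields $X_j$ and $Y_j$ span two commuting copies of $\mathfrak{su}(2)$, and $T_1,T_2$ commute with both. Such operators exist on $\SU(2)\times\SU(2)\times\T^2$ and on every compact semisimple Lie group of rank at least five. They are Laplacians of left-invariant, hence real analytic and homogeneous, Riemannian metrics.

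Our main result, Theorem \ref{thm:main}, is that \eqref{eq:logcond} cannot be weakened at all for these operators. If $\Omega\ge1$ is nondecreasing and
\[
 \liminf_{\lambda\to\infty}\Omega(\lambda)/\log\lambda=0,
\]
then there is a continuous function $f$ with $\Omega(\Lap)f\in L^2(\G)$ such that
\[
 \limsup_{\lambda\to\infty}|S_\lambda f(x)|=\infty\quad\text{for almost every }x\in\G.
\]
We also find the critical modulus of continuity in the logarithmic scale. A modulus $O(\log^{-a}(1/t))$ guarantees \eqref{eq:Luzin} if and only if $a>1$.

The reason is the following. The operator $\Lap_0$ is a scalar on the matrix coefficients of an irreducible representation. There the order of summation is decided by the second term of \eqref{eq:L}, however small $\epsilon$ is. In suitable representations the symbol of this term describes a spin in a slowly reversing magnetic field, the situation studied by Majorana \cite{Majorana}. By the adiabatic principle, see Kato \cite{Kato}, the spin follows the field. We obtain a function $f$ for which $e^{\i t\Lap}f(x)$ behaves like a multiple of $\sgn(t)e^{\i tN(x)}$ over a long range of times, with a frequency $N(x)$ that varies with $x$. The terms of the expansion of $f$ at $x$ are then distributed like $1/(\lambda-N(x))$. This is the pattern behind Menshov's extremal orthogonal system \cite{Menshov}, see \cite[Chapter IX]{Kashin}.

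If homogeneity, analyticity and the sharp rate are given up, a different and softer argument works in dimension two. We prove that \eqref{eq:Luzin} fails in $L^2$ for smooth metrics on $\mathbb S^2$ arbitrarily close to the round one. Taking products gives counterexamples in every dimension greater than one. We stress that we do not decide \eqref{eq:Luzin} for bi-invariant metrics themselves, in particular not for flat tori, nor for round spheres.

The paper is arranged in the following way. Section \ref{SEC:prelim} recalls matrix symbols and spectral sums, and defines the operators \eqref{eq:L}. Section \ref{SEC:unitary} approximates the unitary groups generated by their symbols. From this we derive lower bounds for the maximal partial sum in Section \ref{SEC:maximal}, and the divergence theorems in Section \ref{SEC:divergence}. Section \ref{SEC:sphere} treats the two-sphere. Three technical lemmas are proved in Section \ref{SEC:appendix}.

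\section{Preliminaries about matrix symbols and spectral sums}
\label{SEC:prelim}

Let $\G$ be a compact connected Lie group of dimension $d$. Haar measures of compact groups have total mass one, and $|E|$ is the measure of a set $E$. We put $\langle t\rangle=1+|t|$. The positive constants $c$ and $C$ may change from line to line, and depend only on $\G$ and $\Lap$.

\subsection{Matrix symbols and functions of invariant operators}

Let $\xi:\G\to\mathrm U(d_\xi)$ be an irreducible representation. Its matrix coefficients $x\mapsto\langle\xi(x)v,w\rangle$ span a space $\mathcal H_\xi$, which is invariant under translations. The symbol of a left-invariant operator $A$ is the matrix $\sigma_A(\xi)=\xi(x)^*(A\xi)(x)$. For a left-invariant vector field $X$ we have $\sigma_X(\xi)=\d\xi(X)$.

Let $\Lap$ be the Laplacian of a left-invariant Riemannian metric. Then $\sigma_\Lap(\xi)$ is Hermitian, and for every function $F$ we have
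\begin{equation}\label{eq:calculus}
 F(\Lap)\langle\xi(\cdot)v,w\rangle=\big\langle\xi(\cdot)F(\sigma_\Lap(\xi))v,w\big\rangle,
\end{equation}
see \cite[Section 4.1]{RW}. In particular, $F(\Lap)$ commutes with left translations.

\subsection{Spectral sums}

We say that $f$ has spectrum in a set $I$ if $f=\mathbf 1_I(\Lap)f$, and we write
\[
 S^*f(x)=\sup_{\lambda}|S_\lambda f(x)|.
\]
The Rademacher--Menshov theorem \cite[Chapter IX]{Kashin} concerns pairwise orthogonal functions $u_j$. It asserts that
\[
 \Big\|\max_{m\le n}\big|\textstyle\sum_{j\le m}u_j\big|\Big\|_2\le C\log(n+1)\,\big\|\textstyle\sum_{j\le n}u_j\big\|_2,
\]
and that $\sum u_j$ converges almost everywhere if $\sum\log^2(j+1)\|u_j\|_2^2<\infty$. The operator $\Lap$ has $O(R^{d/2})$ eigenvalues up to $R$. Hence \eqref{eq:logcond} implies \eqref{eq:Luzin}, and
\begin{equation}\label{eq:RM}
 \|S^*f\|_2\le C\log R\,\|f\|_2\quad\text{if $f$ has spectrum in $[0,R]$, $R\ge2$.}
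\end{equation}

Our lower bounds for $S^*f$ come from the next lemma. For $M\ge1$ we put
\begin{equation}\label{eq:chi}
 \chi_M(t)=e^{-|t|/M}-e^{-|t|}\ge0,\qquad\text{so that}\qquad\int_\R\chi_M(t)\frac{\d t}{|t|}=2\log M.
\end{equation}

\begin{lem}\label{lem:time}
Let $f$ be a finite sum of eigenfunctions of $\Lap$. For all $x\in\G$, $\tau,N\in\R$ and $M\ge1$,
\[
 \bigg|\int_\R\chi_M(t)\,e^{-\i tN}\,(e^{\i t\tau\Lap}f)(x)\,\frac{\d t}{t}\bigg|\le4\pi S^*f(x).
\]
\end{lem}

\begin{proof}
The integral equals $F(\Lap)f(x)$ with
\[
 F(\lambda)=2\i\big(\arctan(M(\tau\lambda-N))-\arctan(\tau\lambda-N)\big).
\]
If $\tau\ne0$, then $F$ vanishes at infinity and $\int|F'|\le4\pi$. The claim follows from $F(\Lap)f=-\int F'(\lambda)S_\lambda f\,\d\lambda$. If $\tau=0$, it follows from $|F|\le4\pi$.
\end{proof}

\subsection{A family of left-invariant Laplacians}\label{SEC:family}

We fix a maximal torus with Lie algebra $\mathfrak t$, and a system of simple roots. By a weight we mean a real linear form $\Lambda$ on $\mathfrak t$ such that $\exp H\mapsto e^{\i\Lambda(H)}$ is a character of the torus. For the Lie theory used below we refer to \cite{Knapp}.

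\begin{df}\label{def:adm}
We call $\G$ \emph{admissible} if it has rank at least five and has two orthogonal simple roots, or if $\G=\SU(2)\times\SU(2)\times\T^2$.
\end{df}

A Dynkin diagram contains no triangle, so every semisimple group of rank at least five is admissible. Until the end of Section \ref{SEC:divergence} we assume that $\G$ is admissible, and we fix orthogonal simple roots $\alpha_1,\alpha_2$.

The two roots determine commuting copies of $\mathfrak{su}(2)$. We choose bases $X_1,X_2,X_3$ and $Y_1,Y_2,Y_3$ of them, with $[X_1,X_2]=X_3$, $[Y_1,Y_2]=Y_3$ and cyclically. We require $X_3,Y_3\in\mathfrak t$ and $\alpha_1(X_3)=\alpha_2(Y_3)=1$. Put $\mathfrak z=\ker\alpha_1\cap\ker\alpha_2\subset\mathfrak t$. The algebra $\mathfrak{su}(2)\oplus\mathfrak{su}(2)\oplus\mathfrak z$ belongs to a closed connected subgroup $\K$, the Levi subgroup defined by $\alpha_1$ and $\alpha_2$.

Consider the sum of all fundamental weights except the one that belongs to $\alpha_2$. Let $\Lambda_0$ be a positive multiple of this sum which lies in the root lattice and for which $\Lambda_0(X_3)$ is an integer. We choose weights $\nu_1,\nu_2$ and elements $T_1,T_2\in\mathfrak z$ such that
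\begin{equation}\label{eq:T}
 \nu_j(X_3)=\nu_j(Y_3)=0,\qquad\Lambda_0(T_j)=0,\qquad\nu_j(T_k)=\delta_{jk}.
\end{equation}
This is possible because the weights vanishing on $X_3$ and $Y_3$ span $\mathfrak z^*$, and because $\dim(\mathfrak z\cap\ker\Lambda_0)\ge2$. Indeed, either $\dim\mathfrak z\ge3$, or $\G=\SU(2)\times\SU(2)\times\T^2$ and $\Lambda_0$ vanishes on $\mathfrak z$.

Let $\Lap_0\ge0$ be the Laplacian of any bi-invariant metric, and define $\Lap$ by \eqref{eq:L}. Each product in \eqref{eq:L} has commuting factors. Thus, for small $\epsilon$, the operator $-\Lap$ is a positive definite symmetric quadratic expression in left-invariant vector fields. Since $\G$ is unimodular, $\Lap$ is the Laplacian of a left-invariant Riemannian metric. It commutes with $\Lap_0$. We fix any $\epsilon\ne0$ so small that
\begin{equation}\label{eq:compare}
 \tfrac12\Lap_0\le\Lap\le2\Lap_0.
\end{equation}

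For a large integer $n$ the weight
\[
 \Lambda=n^{20}\Lambda_0+\alpha_2+\nu_1+n^8\nu_2
\]
is dominant, and it satisfies
\[
 \ell:=\Lambda(X_3)=n^{20}\Lambda_0(X_3),\qquad\Lambda(Y_3)=1,\qquad\Lambda(T_1)=1,\qquad\Lambda(T_2)=n^8.
\]
Let $\xi$ be the representation with highest weight $\Lambda$, and let $w$ be a unit highest weight vector. On $\mathcal H_\xi$ the operator $\Lap_0$ acts as a scalar $\lambda_n\sim|\Lambda_0|^2n^{40}$.

The vector $w$ generates an irreducible $\K$-module $W\cong\C^{2\ell+1}\otimes\C^3$, with spin $\ell$ for the $X_j$ and spin one for the $Y_j$. Put $J_j=-\i\,\d\xi(X_j)$ and $B_j=-\i\,\d\xi(Y_j)$. In the usual orthonormal basis $(e_\mu)_{|\mu|\le\ell}$ of the first factor, with $r=\ell+\frac12$, we have
\begin{equation}\label{eq:J}
 J_3e_\mu=\mu e_\mu,\qquad J_1e_\mu=\tfrac12(a_\mu e_{\mu+1}+a_{\mu-1}e_{\mu-1}),\qquad a_\mu=\sqrt{r^2-(\mu+\tfrac12)^2}.
\end{equation}
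The second factor has an orthonormal basis $\be_1,\be_2,\be_3$ in which $B_jy=-\i\,\be_j\times y$. The $T_j$ act on $W$ as the scalars $\i\Lambda(T_j)$. Therefore $W$ is invariant under the symbol of $\Lap$, and
\begin{equation}\label{eq:P}
 \sigma_\Lap(\xi)|_W=\lambda_n+\epsilon P,\qquad P=J_3B_1+J_1+n^8B_2.
\end{equation}

\section{Unitary groups generated by symbols}
\label{SEC:unitary}

In this section we construct an approximate orbit of the group $e^{\i tP}$ along which the second factor of $W$ changes sign.

We write $\theta$ for the variable on $\T=\R/2\pi\mathbb Z$, and put $D=-\i\partial_\theta$. The symbol $\|\cdot\|$ stands for the norm of $W$ or of $L^2(\T)$. We compare the two spaces through the contraction
\[
 \iota:L^2(\T;\C^3)\to W,\qquad\iota u=\sum_{|\mu|\le\ell}e_\mu\otimes\widehat u(\mu).
\]
Fix $b_0\in C_c^\infty((1,2))$ with $0\le b_0\le1$ and $b_0=1$ on $[\frac54,\frac74]$, and put
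\[
 b(\theta)=b_0(n^5\theta),\qquad N(\theta)=n^{-7}r\cos\theta,\qquad\gamma=n^{-5/2}.
\]
A bounded function supported in $\supp b$ has norm $O(\gamma)$.

\begin{prop}\label{prop:spin}
For every large $n$ there is a smooth function $u:\R\times\T\to\C^3$, supported in $\R\times\supp b$, with the following properties.
\begin{enumerate}
\item For $k=0,1,2$ we have $|D^ku(0,\theta)|\le Cn^{5k}$ and $|D^ku(t,\theta)|\le C(n^8\langle t\rangle)^k$.
\item We have
\[
 \big|u(t,\theta)+\sgn(t)\,e^{\i tN(\theta)}b(\theta)\be_1\big|\le C\big(\langle t\rangle^{-1}+n^{-1}\big).
\]
\item For all $t\in\R$,
\[
 \big\|e^{\i tn^{-7}P}\iota u(0)-\iota u(t)\big\|\le C\gamma\,n^{-1}\langle t\rangle^3.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We first define $u$, then show that it nearly solves a model equation on the circle, and finally pass to $W$.

\medskip
\noindent{\sl Part 1.} Put $\kappa(\theta)=n^{-15}r\sin\theta$, so that $N'=-n^8\kappa$. On $\supp b$ we have $c\le\kappa\le C$ and $|\kappa^{(k)}|\le Cn^{5k}$ for $k\le2$. The functions
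\[
 \phi(q)=\frac{(q,1,0)}{(1+q^2)^{1/2}},\qquad\psi(q)=\frac{(0,0,1)}{(1+q^2)^{3/2}}
\]
are bounded together with all their derivatives, and they satisfy
\begin{equation}\label{eq:cross}
 (q,1,0)\times\phi(q)=0,\qquad(q,1,0)\times\psi(q)=\frac{(1,-q,0)}{(1+q^2)^{3/2}}=\phi'(q).
\end{equation}
With $q=-\kappa(\theta)t$ we define
\[
 \Xi=\phi(q)-\frac\kappa n\,\psi(q),\qquad u(t,\theta)=e^{\i tN(\theta)}\,b(\theta)\,\Xi(t,\theta).
\]
By the chain rule,
\begin{equation}\label{eq:amp}
 |D^k(b\Xi)|\le C(n^5\langle t\rangle)^k,\qquad k=0,1,2.
\end{equation}
Together with $|N'|\le Cn^8$ and $|N''|\le Cn^{13}$ this gives (1). Statement (2) follows from $\phi(q)=\sgn(q)\be_1+O(\langle q\rangle^{-1})$ and $\kappa\ge c$.

\medskip
\noindent{\sl Part 2.} Consider the operator
\[
 H=DB_1+r\cos\theta+n^8B_2
\]
on $L^2(\T;\C^3)$. We have $n^{-7}tN'=nq$ and $(qB_1+B_2)y=-\i(q,1,0)\times y$. It follows that
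\[
 (-\i\partial_t-n^{-7}H)u=e^{\i tN}\Big(-\i\,b\big(\partial_t\Xi-n(q,1,0)\times\Xi\big)-n^{-7}B_1D(b\Xi)\Big).
\]
Now $\partial_t\Xi=-\kappa\phi'(q)+n^{-1}\kappa^2\psi'(q)$, while $n(q,1,0)\times\Xi=-\kappa\phi'(q)$ by \eqref{eq:cross}. The difference is $O(n^{-1})$. Using \eqref{eq:amp} for the last term, we obtain
\begin{equation}\label{eq:model}
 \|(-\i\partial_t-n^{-7}H)u(t)\|\le C\gamma\big(n^{-1}+n^{-2}\langle t\rangle\big).
\end{equation}

\medskip
\noindent{\sl Part 3.} We have $J_3\iota=\iota D$, and the $B_j$ commute with $\iota$. Moreover
\[
 0\le r-a_\mu\le(\mu+\tfrac12)^2/r,\qquad-\ell-1\le\mu\le\ell.
\]
Comparing \eqref{eq:J} with multiplication by $r\cos\theta$, and using (1), we get
\[
 \|(P\iota-\iota H)u(t)\|\le Cr^{-1}\|(1+D^2)u(t)\|\le C\gamma\,n^{-4}\langle t\rangle^2.
\]
This estimate and \eqref{eq:model} yield
\[
 \|(-\i\partial_t-n^{-7}P)\iota u(t)\|\le C\gamma\,n^{-1}\langle t\rangle^2.
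\]
Since $P$ is Hermitian, (3) follows from Duhamel's formula.
\end{proof}

\section{Lower bounds for the maximal partial sum}
\label{SEC:maximal}

In this section we show that \eqref{eq:RM} is sharp, in a strong sense.

\subsection{A single matrix coefficient}

For $v\in W$ we write $f_v(x)=\langle\xi(x)v,w\rangle$. We need an explicit formula for $f_v$ on $\K$. This group is a quotient of the product of $\SU(2)\times\SU(2)$ with a torus, and the torus acts on $W$ by scalars. Let $(k_1,k_2)$ be the $\SU(2)\times\SU(2)$ component of an element $k$. Write $w=e_\ell\otimes\zeta_0$, let $(z_1,z_2)$ be the first row of $k_1$, and put
\[
 s=|z_1|^2,\qquad\theta=\arg(z_1/z_2),\qquad\zeta=k_2^{-1}\zeta_0\in\C^3.
\]
Realise spin $\ell$ as a symmetric power of $\C^2$. For $v=\sum e_\mu\otimes v_\mu$ we then find
\begin{equation}\label{eq:coeff}
 f_v(k)=\omega(k)\sum_{|\mu|\le\ell}\beta_\mu(s)\,e^{\i\mu\theta}\langle v_\mu,\zeta\rangle,\qquad
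 \beta_\mu(s)^2=\binom{2\ell}{\ell+\mu}s^{\ell+\mu}(1-s)^{\ell-\mu},
\end{equation}
where $\beta_\mu\ge0$, and $\omega(k)$ has modulus one and does not depend on $v$.

Under Haar measure $s$, $\theta$ and $\zeta$ are independent, and $s$ and $\theta$ are uniformly distributed. By Schur orthogonality, $|\langle\be_1,\zeta\rangle|^2$ has mean $\frac13$. Hence $|\langle\be_1,\zeta\rangle|\ge\frac12$ with probability at least $\frac1{12}$.

\begin{prop}\label{prop:block}
For every large $n$ there are $f\in\mathcal H_\xi$ and $m\in(0,1]$ such that
\[
 \|f\|_\infty\le1,\qquad\|f\|_2^2\le Cm,\qquad|\{S^*f\ge c\log n\}|\ge m.
\]
\end{prop}

\begin{proof}
Let $u$ be as in Proposition \ref{prop:spin}, and let $v=\iota u(0)$. We estimate $f_v$ and $S^*f_v$ on $\K$, and afterwards extend the estimates to $\G$.

\medskip
\noindent{\sl Part 1.} Fix $s$ and $\zeta$ with
\begin{equation}\label{eq:good}
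 |s-\tfrac12|\le\ell^{-1/2},\qquad|\langle\be_1,\zeta\rangle|\ge\tfrac12,
\end{equation}
and define $O:W\to L^2(\T)$ by
\[
 Oy(\theta)=\sum_{|\mu|\le\ell}\frac{\beta_\mu(s)}{\beta_0(s)}\,e^{\i\mu\theta}\langle y_\mu,\zeta\rangle.
\]
Thus $f_y(k)=\omega(k)\beta_0(s)\,Oy(\theta)$ for all $y\in W$. By Lemma \ref{lem:binomial} in the Appendix, $\|O\|\le C$ and
\[
 \|O\iota u(t)-\langle u(t),\zeta\rangle\|\le C\ell^{-1/2}\|Du(t)\|\le C\gamma\,n^{-2}\langle t\rangle.
\]
Combining this with statements (2) and (3) of Proposition \ref{prop:spin}, we obtain
\begin{equation}\label{eq:jump}
 O\big(e^{\i tn^{-7}P}v\big)(\theta)=-\sgn(t)\,e^{\i tN(\theta)}\,b(\theta)\langle\be_1,\zeta\rangle+\mathcal E(t,\theta),
\end{equation}
where
\[
 \|\mathcal E(t,\cdot)\|\le C\gamma\big(\langle t\rangle^{-1}+n^{-1}\langle t\rangle^3\big).
\]

\medskip
\noindent{\sl Part 2.} Let $\tau=n^{-7}/\epsilon$ and $M=n^{1/3}$. By \eqref{eq:calculus} and \eqref{eq:P},
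\[
 (e^{\i t\tau\Lap}f_v)(k)=e^{\i t\tau\lambda_n}\,\omega(k)\beta_0(s)\,O\big(e^{\i tn^{-7}P}v\big)(\theta).
\]
We apply Lemma \ref{lem:time} at the point $k$ with the frequency $\tau\lambda_n+N(\theta)$. In view of \eqref{eq:chi} and \eqref{eq:jump} this gives
\[
 \frac{4\pi S^*f_v(k)}{\beta_0(s)}\ge b(\theta)\log M-\mathcal E^*(\theta),\qquad
 \mathcal E^*(\theta)=\int_\R\chi_M(t)|\mathcal E(t,\theta)|\frac{\d t}{|t|}.
\]
We have $\chi_M(t)/|t|\le\min\{1,e^{-|t|/M}/|t|\}$. Minkowski's inequality therefore yields
\[
 \|\mathcal E^*\|\le C\gamma(1+n^{-1}M^3)\le C\gamma.
\]
Hence $\mathcal E^*\le\frac12\log M$ outside a set of measure $O(\gamma^2/\log^2n)$. On the other hand, $b=1$ on an arc of measure $\gamma^2/4\pi$. By Lemma \ref{lem:binomial} we have $\beta_0(s)\ge c\ell^{-1/4}$, and the conditions \eqref{eq:good} hold with probability at least $c\ell^{-1/2}$. We conclude that, for large $n$,
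\begin{equation}\label{eq:onK}
 \big|\{k\in\K:S^*f_v(k)\ge c\,\ell^{-1/4}\log n\}\big|\ge c\,\gamma^2\ell^{-1/2}.
\end{equation}

\medskip
\noindent{\sl Part 3.} Schur orthogonality gives
\begin{equation}\label{eq:L2K}
 \|f_v\|_{L^2(\K)}^2=\|v\|^2/\dim W\le C\gamma^2\ell^{-1}.
\end{equation}
By statement (1) of Proposition \ref{prop:spin}, $|v_\mu|\le Cn^{-5}(1+n^{-5}|\mu|)^{-2}$. So the sum of all $|v_\mu|$ is bounded, and the sum over $|\mu|>\ell/2$ is $O(n^5/\ell)$. From \eqref{eq:coeff}, Lemma \ref{lem:binomial} and $\beta_\mu\le1$ we get
\begin{equation}\label{eq:supK}
 \|f_v\|_{L^\infty(\K)}\le C\ell^{-1/4}+Cn^5/\ell\le C\ell^{-1/4}.
\end{equation}

\medskip
\noindent{\sl Part 4.} Let $\varrho$ and $\eta$ be as in Lemma \ref{lem:levi} in the Appendix. Every partial sum $S_\lambda f_v$ has the form $f_y$ with $y\in W$. So for each $g\in\G$ there is $k_g\in\K$ such that
\[
 |f_v(gk_gk)|=\varrho(g)|f_v(k)|,\qquad S^*f_v(gk_gk)=\varrho(g)S^*f_v(k),\qquad k\in\K.
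\]
We integrate first over the coset $g\K$ and then over $g$. Since $\varrho\le1$, the estimate \eqref{eq:supK} holds on $\G$. The square of the $L^2(\G)$ norm is $\eta$ times \eqref{eq:L2K}. Since $\varrho\ge c$ on a set of measure at least $c\eta$, the estimate \eqref{eq:onK} holds on $\G$ with an extra factor $\eta$ on the right. The proposition follows with $f=c\,\ell^{1/4}f_v$ and $m=c\,\eta\gamma^2\ell^{-1/2}$.
\end{proof}

\subsection{Bounded functions}

The number $m$ above is very small. We enlarge the exceptional set by random translations, following Stein \cite{Stein}. The lower bound has the same order as the upper bound \eqref{eq:RM}, and this allows us to truncate the resulting function.

\begin{thm}\label{thm:maximal}
For every sufficiently large $R$ there is a function $h_R$ with spectrum in $[R/32,R]$ such that
\[
 \|h_R\|_\infty\le1,\qquad|\{S^*h_R\ge c\log R\}|\ge\tfrac1{16}.
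\]
\end{thm}

\begin{proof}
Choose $n$ with $4\lambda_n\le R\le8\lambda_n$. Then $\log n$ and $\log R$ are comparable. Let $f$ and $m$ be given by Proposition \ref{prop:block}, and write $c_0$ for the constant in front of $\log n$ there.

\medskip
\noindent{\sl Part 1.} Put $p=\lceil1/m\rceil$. Let $g_1,\dots,g_p$ be Haar distributed points of $\G$, and let $\varepsilon_1,\dots,\varepsilon_p$ be random signs, all independent. Consider
\[
 h(x)=\sum_{j=1}^p\varepsilon_jf(g_jx),\qquad h\in\mathcal H_\xi.
\]
Since $|f|\le1$ and $p\|f\|_2^2\le C$, we have
\[
 \mathbb E\|h\|_4^4\le3\big(p\|f\|_4^4+p^2\|f\|_2^4\big)\le C.
\]

Fix $x$. With probability at least $1-(1-m)^p\ge\frac12$ there are $j$ and $\lambda$ with $|S_\lambda f(g_jx)|\ge c_0\log n$. Given the points and the other signs, one of the two values of $\varepsilon_j$ then makes $|S_\lambda h(x)|\ge c_0\log n$. Thus the set $\{S^*h\ge c_0\log n\}$ has expected measure at least $\frac14$, and so its measure is at least $\frac18$ with probability at least $\frac17$. By Markov's inequality there is a choice of points and signs with
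\begin{equation}\label{eq:h}
 \|h\|_4\le C,\qquad|\{S^*h\ge c_0\log n\}|\ge\tfrac18.
\end{equation}

\medskip
\noindent{\sl Part 2.} Take $\Psi\in C_c^\infty((\frac12,2))$ with $0\le\Psi\le1$ and $\Psi(1)=1$. The operators $\Psi(\Lap_0/\lambda)$ are bounded on $L^\infty(\G)$ uniformly in $\lambda$. Indeed, they are averages of Riesz means of high order, and these are uniformly bounded, see \cite[Section 5.2]{Sogge}. For $A\ge1$ put
\[
 \widetilde h=\Psi(\Lap_0/\lambda_n)\big(h\,\mathbf 1_{\{|h|\le A\}}\big).
\]
Then $\|\widetilde h\|_\infty\le CA$. By \eqref{eq:compare}, both $h$ and $\widetilde h$ have spectrum in $[\lambda_n/4,4\lambda_n]$, which is contained in $[R/32,R]$. Since $\Psi(\Lap_0/\lambda_n)h=h$, we get from \eqref{eq:h} that
\[
 \|h-\widetilde h\|_2\le\|h\,\mathbf 1_{\{|h|>A\}}\|_2\le C/A.
\]
By \eqref{eq:RM} and Chebyshev's inequality,
\[
 |\{S^*(h-\widetilde h)>\tfrac12c_0\log n\}|\le C/A^2.
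\]
We fix $A$, independently of $R$, so that the right-hand side is at most $\frac1{16}$. A constant multiple of $\widetilde h$ is then the required function.
\end{proof}

\section{Divergence of eigenfunction expansions}
\label{SEC:divergence}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $\G$ be admissible, and let $\Lap$ be the Laplacian \eqref{eq:L} defined in Section \ref{SEC:family}. Let $\Omega:[0,\infty)\to[1,\infty)$ be nondecreasing.
\begin{enumerate}
\item If $\liminf_{\lambda\to\infty}\Omega(\lambda)/\log\lambda>0$, then \eqref{eq:Luzin} holds for every $f$ with $\Omega(\Lap)f\in L^2(\G)$.
\item If $\liminf_{\lambda\to\infty}\Omega(\lambda)/\log\lambda=0$, then there is $f\in C(\G)$ with $\Omega(\Lap)f\in L^2(\G)$ such that
\[
 \limsup_{\lambda\to\infty}|S_\lambda f(x)|=\infty\quad\text{for almost every }x\in\G.
\]
\end{enumerate}
In particular, there is a continuous function whose eigenfunction expansion diverges almost everywhere.
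\end{thm}

\begin{proof}
Statement (1) is the known result \eqref{eq:logcond}. We prove (2).

Let $R_k$ be large numbers with $R_{k+1}>64R_k$, and put
\[
 E_k=\{S^*h_{R_k}\ge c\log R_k\},
\]
with $h_{R_k}$ from Theorem \ref{thm:maximal}. Choose $g_k\in\G$ independently according to Haar measure. For each $x$ the events $g_kx\in E_k$ are independent and have probability at least $\frac1{16}$. By the Borel--Cantelli lemma and Fubini's theorem we can fix the $g_k$ so that almost every $x$ satisfies $g_kx\in E_k$ for infinitely many $k$.

For a summable positive sequence $(t_k)$ the function
\begin{equation}\label{eq:f}
 f(x)=\sum_kt_k\,h_{R_k}(g_kx)
\end{equation}
is continuous, and its terms have disjoint spectra. If $g_kx\in E_k$, then there is $\lambda\in[R_k/32,R_k]$ with
\begin{equation}\label{eq:osc}
 |S_\lambda f(x)-S_{R_k/64}f(x)|\ge c\,t_k\log R_k.
\end{equation}

By the assumption in (2), we can choose the $R_k$ so that also $\log R_k\ge2^k$ and $\Omega(R_k)\le2^{-k}\log R_k$. We take $t_k=k/\log R_k$. Then
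\[
 \sum_kt_k<\infty,\qquad\|\Omega(\Lap)f\|_2\le\sum_kt_k\Omega(R_k)<\infty.
\]
The right-hand side of \eqref{eq:osc} equals $ck$, so the partial sums are unbounded almost everywhere. The last assertion of the theorem is the case $\Omega=1$.
\end{proof}

Let $\omega_f(t)$ be the supremum of $|f(x)-f(y)|$ over all pairs of points at distance at most $t$.

\begin{thm}\label{thm:modulus}
Let $\G$ and $\Lap$ be as in Theorem \ref{thm:main}. If $\omega_f(t)=O(\log^{-a}(1/t))$ as $t\to0$ for some $a>1$, then \eqref{eq:Luzin} holds. There is a function with $\omega_f(t)=O(\log^{-1}(1/t))$ whose expansion diverges almost everywhere.
\end{thm}

\begin{proof}
Mollifying $f$ at scale $t$ gives a function $f_t$ with $\|f-f_t\|_2\le C\omega_f(t)$ and $\|\Lap f_t\|_2\le Ct^{-2}\|f\|_\infty$. With $t=R^{-1/4}$ we obtain
\[
 \|f-S_Rf\|_2\le\|f-f_t\|_2+R^{-1}\|\Lap f_t\|_2=O(\log^{-a}R).
\]
We use this for $R=R_k=\exp(2^k)$. It shows that $\|\log(2+\Lap)f\|_2^2$ is bounded by a multiple of $\sum4^k2^{-2ak}$, which is finite for $a>1$. Hence \eqref{eq:logcond} holds.

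For the second statement take \eqref{eq:f} with $R_k=\exp(2^k)$ and $t_k=2^{-k}$, the sum starting at a large index. By \eqref{eq:osc} the partial sums diverge almost everywhere. The Sobolev embedding shows that $h_{R_k}$ has Lipschitz constant at most $CR_k^d$. If $R_{k+1}^{-2d}<t\le R_k^{-2d}$, we split the sum after the $k$-th term and find
\[
 \omega_f(t)\le CR_k^d\,t+2^{1-k}\le C2^{-k}\le C/\log(1/t).\qedhere
\]
\end{proof}

\begin{rem}
For any orthonormal basis of eigenfunctions, listed by increasing eigenvalue, the $S_\lambda f$ occur among the partial sums of the expansion of $f$. The divergence in Theorems \ref{thm:main} and \ref{thm:modulus} therefore holds for every such basis.
\end{rem}

\section{Divergence on the two-sphere}
\label{SEC:sphere}

In this section we again prescribe the order of summation inside one large eigenspace, now by a smooth perturbation of the metric. The splitting of multiple eigenvalues is a familiar tool, see Colin de Verdi\`ere \cite{CdV}.

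We use the theorem of Kolmogorov and Zahorski \cite{Zahorski} that a rearranged $L^2$ Fourier series can diverge almost everywhere, see also \cite[Chapter X]{Kashin}. Normalising distant blocks of such a series gives the following finite form. There is $c_1>0$ such that for every $A$ one can find $n$, a permutation $\pi$ of $\{1,\dots,n\}$ and numbers $b_j$ with $\sum|b_j|^2\le1$ for which
\begin{equation}\label{eq:KZ}
 \Big|\Big\{\varphi\in\T:\max_{k\le n}|s_k(\varphi)|\ge A\Big\}\Big|\ge c_1,\qquad s_k(\varphi)=\sum_{\pi(j)\le k}b_je^{\i j\varphi}.
\end{equation}

Let $z$ be the height and $\varphi$ the longitude on $\mathbb S^2$. Measures and norms refer to the normalised round area, and $\Delta_0\ge0$ is the round Laplacian. On functions $p(z)e^{\i\mu\varphi}$ it acts as
\[
 A_\mu=-\partial_z(1-z^2)\partial_z+\mu^2/(1-z^2).
\]
The operator $A_\mu$ has the simple eigenvalues $\ell(\ell+1)$, where $\ell\ge|\mu|$.

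Let $\mathcal V$ be the set of smooth real functions $V=V(z)$ on $\mathbb S^2$ with $|V|<\frac12$ which vanish for $|z|\le\frac12$. With the $C^\infty$ topology it is a Baire space. Multiplying the round metric by $1+V$ gives a metric with Laplacian $\Delta_V=(1+V)^{-1}\Delta_0$.

\begin{thm}\label{thm:sphere}
For every $V$ in a dense $G_\delta$ subset of $\mathcal V$ there is $f\in L^2(\mathbb S^2)$ whose expansion in eigenfunctions of $\Delta_V$ has unbounded partial sums on a set of positive measure.
\end{thm}

\begin{proof}
Let $C_0$ be a large absolute constant. For an integer $m$ let $\mathcal U_m$ be the set of $V\in\mathcal V$ with the following property. There is a finite sum $f$ of eigenfunctions of $\Delta_V$, with eigenvalues greater than $m$, such that
\begin{equation}\label{eq:Um}
 \|f\|_2<C_0,\qquad|\{S^*f>m\}|>c_1/10.
\end{equation}
Only finitely many partial sums enter here, and their cut-off points can be chosen outside the spectrum. The corresponding projections depend continuously on $V$ in the operator norm of $L^2$. Hence $\mathcal U_m$ is open.

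Suppose that $V$ lies in all $\mathcal U_m$. We can then choose functions $f_k$ with spectra in disjoint increasing intervals, satisfying \eqref{eq:Um} with $m\ge k^3$. The function $\sum k^{-2}f_k$ lies in $L^2$. At each point of $\{S^*f_k>k^3\}$ two of its partial sums differ by more than $k$. The points lying in infinitely many of these sets form a set of measure at least $c_1/10$. By Baire's theorem it remains to prove that each $\mathcal U_m$ is dense.

\medskip
\noindent{\sl Part 1.} The functions $V\in\mathcal V$ which vanish for $|z|\le z_1$, for some $z_1\in(\frac12,1)$, are dense in $\mathcal V$. Fix such a $V$, a number $z_*\in(\frac12,z_1)$ and an integer $\varkappa\ge0$. We shall reach $\mathcal U_m$ by a perturbation which is arbitrarily small in $C^\varkappa$.

Take $n$, $\pi$ and $b_j$ from \eqref{eq:KZ} with $A=4m$. Let $\mu_j$, $p_j$, $a_j$, $\Phi$ and $\alpha$ be as in Lemma \ref{lem:legendre} in the Appendix. We let $\ell\to\infty$ along a sequence on which each $a_j$ converges to a limit $a_j^\infty\neq0$. For a complex function $Q_0\in C_c^\infty((\frac12,z_*))$ put $Q=\Re(Q_0e^{-2\i\Phi})$. By Lemma \ref{lem:legendre} and integration by parts in the oscillating terms,
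\[
 \int Qp_j^2\,\d z\longrightarrow\frac{(a_j^\infty)^2}4\,\Re\int\frac{Q_0\,e^{-2\i j\alpha}}{(z_*^2-z^2)^{1/2}}\,\d z.
\]
Since $\alpha'>0$, the functions $e^{-2\i j\alpha}$ are linearly independent on every interval. We can therefore choose $Q_0$ so that the limit equals $-\pi(j)$ for each $j$. Put $t=\ell^{-\varkappa-3}$. Then $tQ\to0$ in $C^\varkappa$, and $V+tQ\in\mathcal V$ for large $\ell$.

\medskip
\noindent{\sl Part 2.} Let $E=\ell(\ell+1)$. By the min-max principle the problem
\[
 A_{\mu_j}u_j=E_j(1+tQ)u_j,\qquad\int u_j^2\,\d z=1,
\]
has a real solution with $E_j=E(1+O(t))$. Then $(A_{\mu_j}-E)u_j=O(t\ell^2)$ in $L^2$. The other eigenvalues of $A_{\mu_j}$ are at distance at least $2\ell$ from $E$. So, for the right choice of sign, $u_j-p_j=O(t\ell)$ in $L^2$. Taking the inner product of the equation with $p_j$ gives
\begin{equation}\label{eq:order}
 E_j=E\big(1+t\pi(j)+o(t)\big).
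\end{equation}

Fix $z_2\in(z_*,z_1)$. For $|z|\ge z_2$ we have $Q=0$ and $\mu_j^2/(1-z^2)-E_j\ge c_2\ell^2$, where $c_2>0$ does not depend on $\ell$. Let $\chi$ be a cut-off function supported in this region. Testing the equation with $\chi^2u_j$ gives
\[
 c_2\ell^2\int\chi^2u_j^2\,\d z\le\int|\chi'|^2u_j^2\,\d z.
\]
Iterating with nested cut-offs shows that the $L^2$ norm of $u_j$ on $\{|z|\ge z_1\}$ is $O(\ell^{-\infty})$. For $U_j=u_je^{\i\mu_j\varphi}$ we conclude that
\[
 (\Delta_{V+tQ}-E_j)U_j=-\frac{E_jV}{1+V+tQ}\,U_j=O(\ell^{-\infty})\quad\text{in }L^2.
\]
Let $\widetilde U_j$ be the spectral projection of $U_j$, for the operator $\Delta_{V+tQ}$, onto the interval of length $tE/2$ centred at $E(1+t\pi(j))$. These intervals are disjoint and are ordered according to $\pi$. By \eqref{eq:order} and the spectral theorem,
\[
 \|\widetilde U_j-p_je^{\i\mu_j\varphi}\|_2\to0.
\]

\medskip
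\noindent{\sl Part 3.} Put $f=\sum_jb_ja_j^{-1}\widetilde U_j$. The numbers $|a_j|$ are bounded below by an absolute constant, so $\|f\|_2<C_0$ for large $\ell$. By Lemma \ref{lem:legendre}, the partial sum of $f$ at $\lambda=E(1+t(k+\frac12))$ equals
\[
 \frac{e^{\i\mu_0\varphi+\i\Phi}}{2(z_*^2-z^2)^{1/4}}\Big(s_k(2\varphi-\alpha)+e^{-2\i\Phi}s_k(2\varphi+\alpha)\Big)
\]
on the band $\{|z|\le\frac14\}$, up to an error tending to zero in $L^2$. The first factor has modulus at least $\frac12$.

For complex numbers $a$ and $b$, the inequality $|a+e^{\i\vartheta}b|\ge|a|$ holds for at least half of all $\vartheta\in\T$. By \eqref{eq:KZ}, the open set of triples $(z,\varphi,\vartheta)$ with $|z|<\frac14$ and
\[
 \max_k|s_k(2\varphi-\alpha)+e^{\i\vartheta}s_k(2\varphi+\alpha)|>3m
\]
therefore has measure at least $c_1/8$ in $\mathbb S^2\times\T$. This set does not depend on $\ell$. By the Riemann--Lebesgue lemma, the triple $(z,\varphi,-2\Phi(z))$ becomes equidistributed in the product of the band with $\T$ as $\ell\to\infty$. Hence \eqref{eq:Um} holds for large $\ell$, and $V+tQ\in\mathcal U_m$.
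\end{proof}

\begin{rem}
A counterexample on a closed manifold gives one on its Riemannian product with any other closed manifold, by extending the function constantly along the second factor. Thus \eqref{eq:Luzin} fails in $L^2$ for smooth metrics in every dimension $d\ge2$. The conclusions of Theorem \ref{thm:main} hold for homogeneous metrics in every dimension $d\ge8$.
\end{rem}

\section{Appendices}
\label{SEC:appendix}

Here we prove the three auxiliary statements used above.

\subsection{Highest weight vectors and Levi subgroups}

We keep the notation of Sections \ref{SEC:family} and \ref{SEC:maximal}. Let $\Pi$ be the orthogonal projection onto $W$, and put
\[
 \varrho(g)=\|\Pi\xi(g)^{-1}w\|\in[0,1],\qquad\eta=\int_\G\varrho(g)^2\,\d g.
\]

\begin{lem}\label{lem:levi}
\begin{enumerate}
\item For every $g\in\G$ there is $k_g\in\K$ such that
\[
 |f_y(gk_gk)|=\varrho(g)|f_y(k)|\quad\text{for all $y\in W$ and $k\in\K$.}
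\]
\item We have $\eta>0$ and $|\{\varrho\ge c\}|\ge c\eta$, where $c$ does not depend on $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Extend $\xi$ holomorphically to the complexification $\G_\C$. Let $U^\pm$ be the unipotent radicals of the two opposite standard parabolic subgroups with Levi factor $\K_\C$. The group $U^+$ fixes $w$ and is normalised by $\K_\C$, so it fixes $W$ pointwise. Since $\xi(U^-)^*=\xi(U^+)$, we have $\Pi\xi(u^-)=\Pi$ for $u^-\in U^-$. Consequently
\[
 \Pi\xi(u^-ku^+)w=\xi(k)w,\qquad u^\pm\in U^\pm,\quad k\in\K_\C.
\]
By the Iwasawa decomposition of $\K_\C$, this vector lies in the closed cone $\C\,\xi(\K)w$. The set $U^-\K_\C U^+$ is dense in $\G_\C$, so $\Pi\xi(g)^{-1}w$ lies in the same cone for every $g$. Up to a factor of modulus one it thus equals $\varrho(g)\xi(k_g)w$ for some $k_g\in\K$. The claim now follows from
\[
 f_y(gk_gk)=\langle\xi(k_gk)y,\Pi\xi(g)^{-1}w\rangle.
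\]

(2) Let $d_\G(\Lambda)$ and $d_\K(\Lambda)$ be the dimensions of the irreducible representations of $\G$ and $\K$ with highest weight $\Lambda$. The power $f_w^j$ is the diagonal matrix coefficient of a unit highest weight vector of weight $j\Lambda$. By (1) and Schur orthogonality on both groups,
\[
 \int_\G\varrho^{2j}\,\d g=\frac{d_\K(j\Lambda)}{d_\G(j\Lambda)}.
\]
Let $p$ be the number of positive roots. Weyl's dimension formula gives $d_\G(2\Lambda)\le2^pd_\G(\Lambda)$ and $d_\K(2\Lambda)\ge d_\K(\Lambda)$. Therefore
\[
 2^{-p}\eta\le\int_\G\varrho^4\,\d g\le2^{-p-1}\eta+|\{\varrho^2\ge2^{-p-1}\}|,
\]
which proves (2).
\end{proof}

\subsection{Binomial weights}

\begin{lem}\label{lem:binomial}
Let $\ell$ be large, and let $\beta_\mu$ be defined by \eqref{eq:coeff}.
\begin{enumerate}
\item If $|\mu|\le\ell/2$, then $\beta_\mu(s)\le C\ell^{-1/4}$ for all $s\in[0,1]$.
\item If $|s-\frac12|\le\ell^{-1/2}$, then $\beta_0(s)\ge c\ell^{-1/4}$ and
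\[
 |\beta_\mu(s)/\beta_0(s)-1|\le C\min\{1,|\mu|\ell^{-1/2}\}
\]
for all integers $\mu$, where we put $\beta_\mu=0$ for $|\mu|>\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\beta_\mu$ is largest at $s=(\ell+\mu)/2\ell$, and Stirling's formula gives (1). The lower bound in (2) follows from
\[
 \beta_0(s)^2=4^{-\ell}\binom{2\ell}\ell\big(1-4(s-\tfrac12)^2\big)^\ell.
\]
For $|\mu|\le\ell$ we have
\[
 \frac{\beta_\mu(s)^2}{\beta_0(s)^2}=\Big(\frac s{1-s}\Big)^\mu\prod_{j=1}^{|\mu|}\Big(1-\frac{2j-1}{\ell+j}\Big).
\]
The product lies between $1-\mu^2/\ell$ and $e^{-\mu^2/2\ell}$, and $\log(s/(1-s))=O(\ell^{-1/2})$. So the quotient is bounded for all $\mu$, and equals $1+O(|\mu|\ell^{-1/2})$ for $|\mu|\le\ell^{1/2}$.
\end{proof}

\subsection{Legendre functions}

Fix $n$ and $z_*\in(\frac12,1)$, and put $\nu=(1-z_*^2)^{1/2}$. For large $\ell$ choose an integer $\mu_0=\nu\ell+O(1)$ such that $\ell-\mu_0$ is even, and put $\mu_j=\mu_0+2j$. Let $p_j$ be a real eigenfunction of $A_{\mu_j}$ with eigenvalue $\ell(\ell+1)$, normalised in $L^2(-1,1)$.

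\begin{lem}\label{lem:legendre}
For $1\le j\le n$ and $\ell\to\infty$ we have
\[
 p_j(z)=a_j\,(z_*^2-z^2)^{-1/4}\cos\big(\Phi(z)-j\alpha(z)\big)+O(\ell^{-1}),
\]
locally uniformly in $|z|<z_*$. Here $\alpha$ is smooth and independent of $\ell$, with $\alpha'>0$. The functions $\Phi'/\ell$ converge to a positive function, locally uniformly with all derivatives. For large $\ell$ the numbers $|a_j|$ lie between two positive absolute constants.
\end{lem}

\begin{proof}
In the variable $y=\operatorname{artanh}z$ the equation becomes
\[
 \partial_y^2p_j+k_j^2p_j=0,\qquad k_j^2=\ell(\ell+1)(1-z^2)-\mu_j^2=\ell^2(z_*^2-z^2)+O(\ell).
\]
The function $p_j$ is even, because $\ell-\mu_j$ is even. The Liouville--Green approximation \cite[Chapter 6]{Olver} gives
\[
 p_j=p_j(0)\Big(\frac{k_j(0)}{k_j}\Big)^{1/2}\Big(\cos\int_0^yk_j\,\d y+O(\ell^{-1})\Big).
\]
Moreover $k_j-k_0=-2j\nu(z_*^2-z^2)^{-1/2}+O(\ell^{-1})$. This is the asserted formula, with an error $O(|a_j|\ell^{-1})$ and with
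\[
 a_j=z_*^{1/2}p_j(0),\qquad\Phi=\int_0^yk_0\,\d y,\qquad\alpha=2\nu\int_0^y(z_*^2-z^2)^{-1/2}\,\d y.
\]

It remains to estimate $a_j$. The three-term recurrence in the degree for the associated Legendre functions gives
\[
 \int z^2p_j^2\,\d z=\frac{(\ell+1)^2-\mu_j^2}{4(\ell+1)^2-1}+\frac{\ell^2-\mu_j^2}{4\ell^2-1}\longrightarrow\frac{z_*^2}2.
\]
By Chebyshev's inequality, the integral of $p_j^2$ over $|z|\le0.9z_*$ lies between $\frac13$ and $1$ for large $\ell$. By the formula just proved, this integral equals $a_j^2(\arcsin0.9+o(1))$. Both bounds for $|a_j|$ follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIN} Sh.~A. Alimov, V.~A. Il'in and E.~M. Nikishin, Convergence problems of multiple trigonometric series and spectral decompositions.~I, \emph{Russian Math. Surveys} 31:6 (1976), 29--86.

\bibitem{CS} A. Carbery and F. Soria, Almost-everywhere convergence of Fourier integrals for functions in Sobolev spaces, and an $L^2$-localisation principle, \emph{Rev. Mat. Iberoamericana} 4 (1988), 319--337.

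\bibitem{Carleson} L. Carleson, On convergence and growth of partial sums of Fourier series, \emph{Acta Math.} 116 (1966), 135--157.

\bibitem{Clerc} J.-L. Clerc, Sommes de Riesz et multiplicateurs sur un groupe de Lie compact, \emph{Ann. Inst. Fourier} 24 (1974), 149--172.

\bibitem{CdV} Y. Colin de Verdi\`ere, Construction de laplaciens dont une partie finie du spectre est donn\'ee, \emph{Ann. Sci. \'Ecole Norm. Sup.} 20 (1987), 599--615.

\bibitem{Fefferman} C. Fefferman, On the divergence of multiple Fourier series, \emph{Bull. Amer. Math. Soc.} 77 (1971), 191--195.

\bibitem{Kashin} B.~S. Kashin and A.~A. Saakyan, \emph{Orthogonal series}, Transl. Math. Monogr. 75, Amer. Math. Soc., 1989.

\bibitem{Kato} T. Kato, On the adiabatic theorem of quantum mechanics, \emph{J. Phys. Soc. Japan} 5 (1950), 435--439.

\bibitem{KST} C.~E. Kenig, R.~J. Stanton and P.~A. Tomas, Divergence of eigenfunction expansions, \emph{J. Funct. Anal.} 46 (1982), 28--44.

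\bibitem{Knapp} A.~W. Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem{Majorana} E. Majorana, Atomi orientati in campo magnetico variabile, \emph{Nuovo Cimento} 9 (1932), 43--50.

\bibitem{Meaney} C. Meaney, On almost-everywhere convergent eigenfunction expansions of the Laplace--Beltrami operator, \emph{Math. Proc. Cambridge Philos. Soc.} 92 (1982), 129--131.

\bibitem{MMP} C. Meaney, D. M\"uller and E. Prestini, A.e.\ convergence of spectral sums on Lie groups, \emph{Ann. Inst. Fourier} 57 (2007), 1509--1520.

\bibitem{Menshov} D. Menchoff, Sur les s\'eries de fonctions orthogonales, \emph{Fund. Math.} 4 (1923), 82--105.

\bibitem{Olver} F.~W.~J. Olver, \emph{Asymptotics and special functions}, Academic Press, 1974.

\bibitem{RT} M. Ruzhansky and V. Turunen, \emph{Pseudo-differential operators and symmetries}, Birkh\"auser, 2010.

\bibitem{RTW} M. Ruzhansky, V. Turunen and J. Wirth, H\"ormander class of pseudo-differential operators on compact Lie groups and global hypoellipticity, \emph{J. Fourier Anal. Appl.} 20 (2014), 476--499; arXiv:1004.4396.

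\bibitem{RW} M. Ruzhansky and J. Wirth, Global functional calculus for operators on compact Lie groups, \emph{J. Funct. Anal.} 267 (2014), 144--172.

\bibitem{Sogge} C.~D. Sogge, \emph{Fourier integrals in classical analysis}, Cambridge University Press, 1993.

\bibitem{ST} R.~J. Stanton and P.~A. Tomas, Polyhedral summability of Fourier series on compact Lie groups, \emph{Amer. J. Math.} 100 (1978), 477--493.

\bibitem{Stein} E.~M. Stein, On limits of sequences of operators, \emph{Ann. of Math.} 74 (1961), 140--170.

\bibitem{Zahorski} Z. Zahorski, Une s\'erie de Fourier permut\'ee d'une fonction de classe $L^2$ divergente presque partout, \emph{C. R. Acad. Sci. Paris} 251 (1960), 501--503.

\end{thebibliography}

\end{document}
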